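\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Srn{{\mathcal S}(\R^N)}
\newcommand\goto{\mathop{\longrightarrow}}

\begin{document}

\title[Large data scattering for the supercritical NLS]{Large data scattering for the energy-supercritical defocusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behavior of weak solutions of $iu_t+\Delta u+\kappa|u|^\alpha u=0$ on $\R^N$. For $\kappa<0$ and $\alpha>\frac4{N-2}$, we prove that every initial value of finite energy gives rise to a global weak solution which scatters in $H^s$ for all $s<1$, provided $N\ge4$, or $N=3$ and $\alpha\le6$. No smallness, symmetry, weight or bound on a critical norm is assumed. For radial data in dimension $3$, all supercritical powers are allowed. When $\Im\kappa>0$, we prove in every dimension that all weak $L^2$ solutions scatter if $\alpha>\frac2N$, and tend to $0$ if $\alpha\le\frac2N$.
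\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to prove scattering for large solutions of the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
iu_t+\Delta u+\kappa|u|^\alpha u=0
\end{equation}
on $\R^N$, in a range of powers where smooth solutions can develop singularities. Throughout, we write
\[
p=\alpha+2,\qquad F(u)=\kappa|u|^\alpha u .
\]
A \emph{weak solution} is a bounded, weakly continuous function $u:[0,\infty)\to L^2(\R^N)$ which belongs to $L^p((0,T)\times\R^N)$ for all $T<\infty$ and satisfies~\eqref{NLS} in the sense of distributions. It \emph{scatters} in a space $X$ if $e^{-it\Delta}u(t)$ has a strong limit in $X$ as $t\to\infty$.

Consider first the defocusing case $\kappa<0$ in dimension $N\ge3$, for which the energy is
\[
E(u)=\frac12\int_{\R^N}|\nabla u|^2+\frac{|\kappa|}{\alpha+2}\int_{\R^N}|u|^{\alpha+2}.
\]
All $H^1$ solutions are global and scatter if $\frac4N<\alpha<\frac4{N-2}$ (see~\cite{GV2}), and also if $\alpha=\frac4{N-2}$ (see~\cite{CKSTT2,RV,Visan}). Bourgain~\cite{Bourgain} conjectured that global regularity and scattering persist in the energy-supercritical range $\alpha>\frac4{N-2}$. The first half of this conjecture is false. Smooth solutions which blow up in finite time were constructed for certain powers in dimensions $N\ge5$ in~\cite{MRRS}, and recently for $(N,\alpha)=(3,26)$, $(4,8)$, $(5,6)$ in~\cite{BCGS}.

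On the other hand, every initial value of finite energy has a global weak solution~\cite{GV1}, so the second half of the conjecture still makes sense. To our knowledge, it has remained open for every supercritical power. The available scattering results assume that a critical norm is small~\cite{CW}, or that it stays bounded~\cite{KV}, or that the initial value has a special structure~\cite{BDSW}. Arguments based on the pseudo-conformal law, such as that of~\cite{TY}, need $|\cdot|u_0\in L^2(\R^N)$.

We construct weak solutions in the usual way, by saturating the nonlinearity. (Compare~\cite[Section~4]{AC}.) Given $u_0\in H^1(\R^N)\cap L^p(\R^N)$ and $n\ge1$, let $u_n$ be the global solution of
\begin{equation}\label{NLSn}
i\partial_tu_n+\Delta u_n+\kappa g_n(|u_n|^2)u_n=0,\qquad u_n(0)=u_0,
\end{equation}
where $g_n(\rho)=\min\{\rho,n\}^{\frac\alpha2}$. A \emph{limit solution} with initial value $u_0$ is the limit of any subsequence of $(u_n)$ which converges in $C([0,T],L^2(B))$ for all $T<\infty$ and all balls $B$. Our main result is as follows.

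\begin{thm}\label{Main}
Let $\kappa<0$, $N\ge3$, $\alpha>\frac4{N-2}$ and $u_0\in H^1(\R^N)\cap L^{\alpha+2}(\R^N)$. If $N=3$, assume in addition that either $\alpha\le6$ or $u_0$ is radially symmetric. Limit solutions with initial value $u_0$ exist, and they are weak solutions of~\eqref{NLS}. For every such solution $u$, there exists $u^+\in H^1(\R^N)$ such that
\begin{equation}\label{Main1}
\|u(t)-e^{it\Delta}u^+\|_{H^s}\goto_{t\to\infty}0
\end{equation}
for all $0\le s<1$. Moreover, $\|u^+\|_{L^2}=\|u_0\|_{L^2}$ and $\frac12\|\nabla u^+\|_{L^2}^2\le E(u_0)$.
\end{thm}

Thus, whatever singularities may form, all the mass is eventually carried by a single free wave. The theorem covers all supercritical powers in all dimensions $N\ge4$, as well as the septic equation in $\R^3$. It leaves open the case of nonradial data when $N=3$ and $\alpha>6$, and it does not assert convergence in $H^1$. It applies to weak solutions obtained by other procedures only if they satisfy a Morawetz estimate, see Remark~\ref{Rem2}.

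If the nonlinearity is dissipative, however slightly, then the restrictions on the dimension and on the data disappear, and the threshold for scattering is the Fujita exponent.

\begin{thm}\label{Diss}
Let $N\ge1$, $\alpha>0$ and $\Im\kappa>0$, and let $u$ be a weak solution of~\eqref{NLS}.
\begin{enumerate}[{\rm (i)}]
\item If $\alpha>\frac2N$, then $u$ scatters in $L^2(\R^N)$.
\item If $\alpha\le\frac2N$, then $\|u(t)\|_{L^2}\to0$ as $t\to\infty$.
\end{enumerate}
\end{thm}

Here the sign and the size of $\Re\kappa$ are arbitrary. If $\alpha<\frac4N$, the theorem applies to every $u_0\in L^2(\R^N)$, since the local solution given by the argument of~\cite{Tsutsumi} is global by~\eqref{Mass} below. For large data with additional regularity and spatial decay, property~(ii) is known, together with rates. (See~\cite{HLN,GKS,KMS}.)

Our starting point for Theorem~\ref{Diss} is the paper of Cazenave, Correia, Dickstein and Weissler~\cite{CCDW}, which treats the case $\Im\kappa<0$ and the scattering of small solutions. We take from it the idea of arguing at the level of the mass identity and its localized versions, where the nonlinearity is seen only through the $L^{\alpha+2}$ norm. This identity is valid for all weak solutions, however large $\alpha$ is. For Theorem~\ref{Main}, we place the nonlinear term in a space-time Lebesgue space whose exponents are \emph{not} admissible, and rely directly on the dispersive estimate. Non-admissible exponents are also used in~\cite{CCDW}, for small solutions.

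The proof of Theorem~\ref{Main} goes as follows. The interaction Morawetz estimate of~\cite{CKSTT1,TVZ} puts $F(u)$ in a space $L^q_tL^{r'}_x$ with $q>2$. This is beyond the reach of the usual Strichartz estimates, and at first yields only a weak limit $u^+$. The mass identity shows that $\|u(t)-e^{it\Delta}u^+\|_{L^2}$ has a limit, so that it is enough to control this quantity at well chosen times. We do so by pairing the Duhamel formula from the past with the one from the future. This ``double Duhamel'' argument comes from~\cite{CKSTT2,Tao}, see also~\cite{KV}. In~\cite{Tao,KV} it is used in dimensions $N\ge5$, for solutions which are bounded in a subcritical or critical norm. Here no such bound is available, and it is the freedom to average over the time of observation which allows us to reach the dimensions $4$ and $3$.

Section~\ref{Super} contains the proof of Theorem~\ref{Main}, and Section~\ref{Dissip} that of Theorem~\ref{Diss}.

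\section{Supercritical scattering}\label{Super}

We write $(f,g)=\int_{\R^N}f\overline g$. We begin with the mass identity, in a polarized form which will be used again in Section~\ref{Dissip}.

\begin{lem}\label{Lmass}
Let $\kappa\in\C$ and $\alpha>0$. If $u,v$ are weak solutions of~\eqref{NLS}, then
\begin{equation}\label{Polar}
(u(t),v(t))-(u(s),v(s))=i\int_s^t\bigl[(F(u),v)-(u,F(v))\bigr]\,d\tau
\end{equation}
for $0\le s\le t$. In particular,
\begin{equation}\label{Mass}
\|u(t)\|_{L^2}^2+2\Im\kappa\int_0^t\|u(\tau)\|_{L^p}^p\,d\tau=\|u(0)\|_{L^2}^2
\end{equation}
and $u\in C([0,\infty),L^2(\R^N))$.
\end{lem}

\begin{proof}
Let $\eta_\varepsilon$ be a standard mollifier in $x$, and set $u_\varepsilon=\eta_\varepsilon*u$, $v_\varepsilon=\eta_\varepsilon*v$. We have $F(u)\in L^{p'}((0,T)\times\R^N)$ with $p'<2$, so that
\[
\partial_tu_\varepsilon=i\Delta u_\varepsilon+i\eta_\varepsilon*F(u)\in L^1((0,T),L^2(\R^N)),
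\]
and similarly for $v_\varepsilon$. We may therefore differentiate $(u_\varepsilon,v_\varepsilon)$. The terms containing the Laplacian cancel. We integrate on $(s,t)$ and let $\varepsilon\to0$. Since mollifiers converge strongly in $L^2$, $L^p$ and $L^{p'}$, we obtain~\eqref{Polar}. The choice $v=u$ gives~\eqref{Mass}. Thus $\|u(t)\|_{L^2}$ is continuous, and weak continuity implies strong continuity.
\end{proof}

Given a weak solution $u$, we set
\begin{equation}\label{Defw}
w(t)=e^{-it\Delta}u(t).
\end{equation}
It follows from the equation that
\begin{equation}\label{Duh}
(w(t),\varphi)=(u(0),\varphi)+i\int_0^t(F(u(s)),e^{is\Delta}\varphi)\,ds
\end{equation}
for all $\varphi\in\Srn$. For $2\le r\le\infty$, we let $\delta(r)=N(\frac12-\frac1r)$ and we recall the dispersive estimate
\begin{equation}\label{Disp}
\|e^{it\Delta}\varphi\|_{L^r}\le C|t|^{-\delta(r)}\|\varphi\|_{L^{r'}}.
\end{equation}
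Theorem~\ref{Main} will be deduced from the following criterion, in which the sign of $\kappa$ plays no role.

\begin{thm}\label{Crit}
Let $\kappa\in\R$ and $\alpha>0$, and let $u$ be a weak solution of~\eqref{NLS} which is bounded in $H^1(\R^N)$. Suppose that $2<q<\infty$ and $2<r\le\infty$ satisfy
\begin{equation}\label{Crit1}
\delta(r)\ge2-\frac2q
\end{equation}
and that
\begin{equation}\label{Crit2}
F(u)\in L^q((0,\infty),L^{r'}(\R^N)).
\end{equation}
Then there exists $u^+\in H^1(\R^N)$ such that~\eqref{Main1} holds for all $0\le s<1$.
\end{thm}

Condition~\eqref{Crit1} can be written $\frac2{q'}\le\delta(r)$. Since $q'<2$, the pair $(q',r)$ is not admissible, even in the case of equality.

\begin{proof}[Proof of Theorem~$\ref{Crit}$]
Set
\[
h(t)=\|F(u(t))\|_{L^{r'}},\qquad\sigma=2-\frac2q=\frac2{q'}\in(1,2),\qquad A=\sup_{t\ge0}\|\nabla u(t)\|_{L^2}.
\]

\smallskip
\noindent\emph{Step 1. The weak limit.}
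Let $\varphi\in\Srn$. By~\eqref{Disp} and~\eqref{Crit1}, we have $\|e^{is\Delta}\varphi\|_{L^r}\le C_\varphi(1+s)^{-\sigma}$, and this function belongs to $L^{q'}(0,\infty)$. Hence the integral in~\eqref{Duh} converges as $t\to\infty$. Since $w$ is bounded in $H^1$, there exists $u^+\in H^1(\R^N)$ such that
\begin{equation}\label{Weak}
w(t)\rightharpoonup u^+\quad\text{in }H^1(\R^N)\text{ as }t\to\infty,
\end{equation}
and $\|\nabla u^+\|_{L^2}\le A$. By~\eqref{Mass}, $\|w(t)\|_{L^2}=\|u(0)\|_{L^2}$ for all $t$. Expanding the square, we deduce that
\begin{equation}\label{Defect}
\|w(t)-u^+\|_{L^2}^2\goto_{t\to\infty}\|u(0)\|_{L^2}^2-\|u^+\|_{L^2}^2 .
\end{equation}
To prove convergence in $L^2$, it is therefore enough to find one sequence $t_n\to\infty$ along which $w(t_n)\to u^+$.

\smallskip
\noindent\emph{Step 2. Choice of the times $t_n$.}
Define
\begin{equation}\label{DefI}
I(t)=\int_t^\infty\int_0^t(s-\tau)^{-\sigma}h(s)h(\tau)\,d\tau\,ds\in[0,\infty].
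\end{equation}
We claim that for all $T>0$
\begin{equation}\label{Aver}
\frac1T\int_T^{2T}I(t)\,dt\le C\|h\|_{L^q(0,\infty)}\|h\|_{L^q(T,\infty)},
\end{equation}
where $C$ depends only on $q$. Indeed, given $\tau<s$, the set of $t\in(T,2T)$ such that $\tau<t<s$ has measure at most $\min\{s-\tau,T\}$, and it is empty unless $s>T$ and $\tau<2T$. Furthermore, $s-\tau\ge\frac s2$ if $s>4T$ and $\tau<2T$. By Fubini's theorem, the left-hand side of~\eqref{Aver} is at most $I_1+I_2$, where
\begin{align*}
I_1&=\frac1T\int_T^{4T}\int_0^s(s-\tau)^{1-\sigma}h(s)h(\tau)\,d\tau\,ds,\\
I_2&=2^\sigma\int_{4T}^\infty s^{-\sigma}h(s)\,ds\int_0^{2T}h(\tau)\,d\tau .
\end{align*}
Since $\sigma<2$, the integral of $\tau^{1-\sigma}$ over $(0,4T)$ equals $CT^{2-\sigma}=CT^{\frac2q}$. Young's inequality, followed by H\"older's inequality (recall that $q>2$), gives
\[
I_1\le CT^{\frac2q-1}\|h\|_{L^2(T,4T)}\|h\|_{L^2(0,4T)}\le C\|h\|_{L^q(T,\infty)}\|h\|_{L^q(0,\infty)}.
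\]
Next, $\sigma q'=2$, so that by H\"older's inequality
\[
I_2\le C\bigl(T^{-\frac1{q'}}\|h\|_{L^q(T,\infty)}\bigr)\bigl(T^{\frac1{q'}}\|h\|_{L^q(0,\infty)}\bigr).
\]
This proves~\eqref{Aver}. The right-hand side of~\eqref{Aver} tends to $0$ as $T\to\infty$, because $q<\infty$. Thus there exists a sequence $t_n\to\infty$ such that
\begin{equation}\label{Itn}
I(t_n)\goto_{n\to\infty}0 .
\end{equation}

\smallskip
\noindent\emph{Step 3. The low frequencies.}
Fix $\chi\in C_c^\infty(\R^N)$ with $0\le\chi\le1$ and $\chi(\xi)=1$ for $|\xi|\le1$. Given $K\ge1$, let $P$ be the Fourier multiplier with symbol $\chi(\xi/K)$. The operator $P$ is bounded $L^{r'}\to L^2$, $L^2\to L^r$ and $L^{r'}\to L^{r'}$. Using the first two properties for $|t|\le1$, and the third one together with~\eqref{Disp} for $|t|\ge1$, we see that
\begin{equation}\label{Kern}
\|P^2e^{it\Delta}\varphi\|_{L^r}\le C_K(1+|t|)^{-\delta(r)}\|\varphi\|_{L^{r'}}\le C_K|t|^{-\sigma}\|\varphi\|_{L^{r'}}.
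\end{equation}
Moreover, \eqref{Duh} implies that
\[
P(w(t_2)-w(t_1))=i\int_{t_1}^{t_2}e^{-is\Delta}PF(u(s))\,ds
\]
for $0\le t_1\le t_2<\infty$, the integral being absolutely convergent in $L^2$. We apply this formula on $(t,T)$ and on $(0,t)$, where $0<t<T$, and take the scalar product. This yields
\begin{multline*}
\bigl(P(w(T)-w(t)),P(w(t)-u(0))\bigr)\\
=\int_t^T\int_0^t\bigl(F(u(s)),P^2e^{i(s-\tau)\Delta}F(u(\tau))\bigr)\,d\tau\,ds .
\end{multline*}
By~\eqref{Kern}, the modulus of the right-hand side is at most $C_KI(t)$. On the left-hand side we let $T\to\infty$ with $t$ fixed, using~\eqref{Weak}, and we obtain
\[
\bigl|\bigl(P(w(t)-u^+),P(w(t)-u(0))\bigr)\bigr|\le C_KI(t).
\]
Writing $w(t)-u(0)=(w(t)-u^+)+(u^+-u(0))$, we conclude that
\begin{equation}\label{Low}
\|P(w(t)-u^+)\|_{L^2}^2\le C_KI(t)+\bigl|\bigl(w(t)-u^+,P^2(u^+-u(0))\bigr)\bigr| .
\end{equation}
It follows from~\eqref{Low}, \eqref{Itn} and~\eqref{Weak} that $P(w(t_n)-u^+)\to0$ in $L^2$ as $n\to\infty$.

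\smallskip
\noindent\emph{Step 4. Conclusion.}
We have $\|(1-P)(w(t)-u^+)\|_{L^2}\le2A/K$ for all $t$. Hence
\[
\limsup_{n\to\infty}\|w(t_n)-u^+\|_{L^2}\le\frac{2A}K .
\]
The sequence $(t_n)$ does not depend on $K$, so that $w(t_n)\to u^+$ in $L^2$. Consequently, the limit in~\eqref{Defect} is $0$. This is~\eqref{Main1} for $s=0$, and the case $0<s<1$ follows by interpolation with the $H^1$ bound.
\end{proof}

We next collect the properties of limit solutions that we need. Estimate~\eqref{Mor1} is the interaction Morawetz estimate of~\cite{CKSTT1,TVZ}, and~\eqref{Mor2} is the estimate of Lin and Strauss~\cite{LS}. We recall the computations, in order to show that the constants are not affected by the saturation of the nonlinearity.

\begin{lem}\label{Llim}
Let $\kappa<0$, $N\ge3$, $\alpha>0$ and $u_0\in H^1(\R^N)\cap L^p(\R^N)$. There exists a limit solution with initial value $u_0$. Every such solution $u$ is a weak solution of~\eqref{NLS}, and $E(u(t))\le E(u_0)$ for all $t\ge0$. Moreover,
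\begin{equation}\label{Mor1}
\sup_{0<\varepsilon\le1}\int_0^\infty\iint\frac{\varepsilon^4|u(t,x)|^2|u(t,y)|^2}{(\varepsilon^2+|x-y|^2)^{\frac72}}\,dx\,dy\,dt<\infty
\end{equation}
and
\begin{equation}\label{Mor2}
\int_0^\infty\int_{\R^N}\frac{|u(t,x)|^p}{|x|}\,dx\,dt<\infty .
\end{equation}
If $u_0$ is radially symmetric, then so is $u(t)$.
\end{lem}

\begin{proof}
Set $G_n(\rho)=\int_0^\rho g_n$ and
\[
E_n(v)=\frac12\int_{\R^N}|\nabla v|^2+\frac{|\kappa|}2\int_{\R^N}G_n(|v|^2)\le E(v).
\]
The map $z\mapsto g_n(|z|^2)z$ is globally Lipschitz on $\C$. Therefore (see~\cite[Theorem~3.3.1]{Caz}), equation~\eqref{NLSn} has a unique global solution for every initial value in $L^2$, and this solution conserves the $L^2$ norm. If the initial value is in $H^1$, then the solution is continuous in $H^1$ and conserves $E_n$. If it is in $H^2$, then the solution belongs to $C(\R,H^2)\cap C^1(\R,L^2)$. By Gronwall's lemma, the dependence on the initial value is continuous in $L^2$. By uniqueness, radial symmetry is preserved.

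\smallskip
\noindent\emph{Step 1. Passage to the limit.}
The sequence $(u_n)$ is bounded in $L^\infty((0,\infty),H^1)$. Since $g_n(|z|^2)\le|z|^\alpha$ and $g_n(\theta\rho)\ge\theta^{\frac\alpha2}g_n(\rho)$ for $0\le\theta\le1$, we have
\[
\bigl|g_n(|z|^2)z\bigr|^{p'}\le g_n(|z|^2)|z|^2\le\frac p2\,G_n(|z|^2).
\]
Thus $g_n(|u_n|^2)u_n$ is bounded in $L^\infty((0,\infty),L^{p'})$, and $\partial_tu_n$ is bounded in $L^\infty((0,\infty),H^{-1}+L^{p'})$. The theorems of Rellich and Arzel\`a--Ascoli now show that limit solutions exist.

Let $u$ be one of them, and restrict to the corresponding subsequence. For every $t\ge0$ we have $u_n(t)\rightharpoonup u(t)$ in $H^1$ and $u_n(t)\to u(t)$ in $L^2_{\rm loc}$, so that $E(u(t))\le E(u_0)$ by Fatou's lemma. The function $u$ is bounded in $L^2$ and continuous in $L^2_{\rm loc}$, hence weakly continuous in $L^2$. After a further extraction, $u_n\to u$ a.e.\ on $(0,\infty)\times\R^N$. The nonlinear terms converge a.e.\ and are bounded in $L^{p'}_{\rm loc}$ with $p'>1$, so they converge in $L^1_{\rm loc}$. Hence $u$ is a weak solution, which is radial if $u_0$ is.

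\smallskip
\noindent\emph{Step 2. The Morawetz estimates.}
Let $v$ be an $H^2$ solution of the equation in~\eqref{NLSn}, and set
\[
\rho=|v|^2,\qquad j=\Im(\overline v\nabla v),\qquad S_{kl}=\Re(\partial_kv\,\partial_l\overline v),
\]
\[
\Pi=|\kappa|\bigl(\rho g_n(\rho)-G_n(\rho)\bigr)=\frac{|\kappa|\alpha}{p}\min\{\rho,n\}^{\frac p2}\ge0 .
\]
Summing over repeated indices, the local conservation laws for mass and momentum are
\begin{equation}\label{Laws}
\partial_t\rho+2\partial_kj_k=0,\qquad\partial_tj_k=\frac12\partial_k\Delta\rho-2\partial_lS_{kl}-\partial_k\Pi .
\end{equation}
Let $a(x)=(\varepsilon^2+|x|^2)^{\frac12}$ and $a_{kl}=\partial_k\partial_la$. The function $a$ is even and convex, $|\nabla a|\le1$, $\Delta a\ge\frac{N-1}a$, and
\begin{equation}\label{Bilap}
-\Delta^2a=\frac{(N-1)(N-3)}{a^3}+\frac{6(N-3)\varepsilon^2}{a^5}+\frac{15\varepsilon^4}{a^7}\ge\frac{15\varepsilon^4}{a^7}.
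\end{equation}
It follows from~\eqref{Laws} that
\begin{equation}\label{One}
\frac d{dt}\int\nabla a\cdot j=\int\Bigl(-\frac12\rho\,\Delta^2a+2a_{kl}S_{kl}+\Pi\,\Delta a\Bigr)\ge(N-1)\int\frac\Pi a
\end{equation}
and
\begin{equation}\label{Two}
\begin{split}
\frac d{dt}\iint\rho(y)\nabla a(x-y)&\cdot j(x)\,dx\,dy\\
={}&\iint\rho(y)\Bigl(-\frac12\rho(x)\Delta^2a(x-y)+\Pi(x)\Delta a(x-y)\Bigr)\,dx\,dy\\
&+2\iint a_{kl}(x-y)\bigl(\rho(y)S_{kl}(x)-j_k(x)j_l(y)\bigr)\,dx\,dy .
\end{split}
\end{equation}
The last integral is nonnegative. To see this, symmetrize it in $(x,y)$, diagonalize the nonnegative matrix $(a_{kl}(x-y))$, and note that for every unit vector $e$
\[
\rho(y)|e\cdot\nabla v(x)|^2+\rho(x)|e\cdot\nabla v(y)|^2\ge2\,|e\cdot j(x)|\,|e\cdot j(y)|.
\]
The quantities which are differentiated in~\eqref{One} and~\eqref{Two} are bounded by $\|v\|_{L^2}\|\nabla v\|_{L^2}$ and $\|v\|_{L^2}^3\|\nabla v\|_{L^2}$, respectively. Integrating in time and using~\eqref{Bilap}, we obtain
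\begin{equation}\label{Both}
\int_0^\infty\int\frac{\min\{\rho,n\}^{\frac p2}}{a(x)}\,dx\,dt+\int_0^\infty\iint\frac{\varepsilon^4\rho(x)\rho(y)}{a(x-y)^7}\,dx\,dy\,dt\le C,
\end{equation}
where $C$ depends on upper bounds for $\|v(0)\|_{L^2}$ and $E_n(v(0))$, but not on $n$ or $\varepsilon$.

We approximate $u_0$ in $H^1$ by functions in $H^2$. By continuous dependence and Fatou's lemma, \eqref{Both} holds for $v=u_n$, with $C$ independent of $n$ and $\varepsilon$. Letting $n\to\infty$ and using Fatou's lemma again, we obtain~\eqref{Mor1}. Letting then $\varepsilon\to0$ in the first term, we obtain~\eqref{Mor2}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Main}$]
Let $u$ be a limit solution. By Lemma~\ref{Llim}, it is a weak solution which is bounded in $H^1\cap L^p$, hence in $L^m$ for all $2\le m\le p$. We check the assumptions of Theorem~\ref{Crit}.

\smallskip
\noindent\emph{The case $N\ge4$.}
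Let $Q$ run over the cubes of the unit lattice, and consider the localized mass
\[
\mu(t)=\sup_Q\int_Q|u(t,x)|^2dx .
\]
Estimate~\eqref{Mor1} with $\varepsilon=1$ shows that $\mu\in L^2(0,\infty)$, and $\mu$ is clearly bounded. Summing over $Q$ the Gagliardo--Nirenberg inequality
\[
\int_Q|u|^{2+\frac4N}\le C\|u\|_{L^2(Q)}^{\frac4N}\|u\|_{H^1(Q)}^2,
\]
we find that $\int_{\R^N}|u(t)|^{2+\frac4N}\le C\mu(t)^{\frac2N}$. Note that $2<2+\frac4N<p$. By interpolation with the bounds in $L^2$ and $L^p$, for every $m\in(2,p)$ there exists $\theta>0$ such that
\begin{equation}\label{Lm}
\|u(t)\|_{L^m}\le C\mu(t)^\theta .
\end{equation}
We now choose $m\in(2,p)$ with $m\ge\alpha+1$, and define $r$ by $r'=\frac m{\alpha+1}$, so that
\[
\delta(r)=N\Bigl(\frac{\alpha+1}m-\frac12\Bigr).
\]
If $\alpha>1$, we take $m=\alpha+1$. Then $r=\infty$ and $\delta(r)=\frac N2\ge2$. If $\alpha\le1$, we take $m$ so close to $2$ that $\delta(r)\ge2$. This is possible because $\delta(r)\to\frac{N\alpha}2>2$ as $m\to2$. In both cases $2<r\le\infty$, and~\eqref{Crit1} holds for every $q$. By~\eqref{Lm},
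\[
\|F(u(t))\|_{L^{r'}}=|\kappa|\,\|u(t)\|_{L^m}^{\alpha+1}\le C\mu(t)^{\theta(\alpha+1)},
\]
so that~\eqref{Crit2} holds for all sufficiently large $q<\infty$.

\smallskip
\noindent\emph{The case $N=3$.}
Here $\alpha>4$. We take $r=\infty$ and $q=4$, for which~\eqref{Crit1} is an equality. We have to show that the bounded function
\[
H(t)=\int_{\R^3}|u(t,x)|^{\alpha+1}dx
\]
belongs to $L^4(0,\infty)$. On $\R^3$, the kernel $\varepsilon^4(\varepsilon^2+|x|^2)^{-\frac72}$ is a constant multiple of an approximate identity. Thus~\eqref{Mor1} and Fatou's lemma imply that
\begin{equation}\label{L4}
u\in L^4((0,\infty)\times\R^3).
\end{equation}
By H\"older's inequality,
\[
H(t)\le\Bigl(\int_{\R^3}|u(t)|^4\Bigr)^{\frac1{\alpha-2}}\Bigl(\int_{\R^3}|u(t)|^{\alpha+2}\Bigr)^{\frac{\alpha-3}{\alpha-2}} .
\]
Therefore $H\in L^{\alpha-2}(0,\infty)$. Since $H$ is bounded, it follows that $H\in L^4(0,\infty)$ if $\alpha\le6$.

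Suppose finally that $u_0$ is radial and $\alpha>4$ is arbitrary. The inequality $|x|\,|u(t,x)|\le C\|u(t)\|_{H^1}$ for radial functions, together with~\eqref{Mor2}, gives $u\in L^{\alpha+3}((0,\infty)\times\R^3)$. Interpolating with~\eqref{L4}, we obtain $H\in L^1(0,\infty)$, hence again $H\in L^4(0,\infty)$.

\smallskip
In all cases Theorem~\ref{Crit} applies and gives~\eqref{Main1}. The equality $\|u^+\|_{L^2}=\|u_0\|_{L^2}$ follows from~\eqref{Mass}. The bound on $\nabla u^+$ follows from~\eqref{Weak} and $E(u(t))\le E(u_0)$.
\end{proof}

\begin{rem}
Let $v\in C([0,T),H^1(\R^N))$ be a solution of~\eqref{NLS} with $v(0)=u_0$, which is bounded on $[0,T']\times\R^N$ for every $T'<T$. By uniqueness for~\eqref{NLSn}, $u_n=v$ on $[0,T']$ for $n$ large. Thus every limit solution extends $v$. Under the assumptions of Theorem~\ref{Main}, this has two consequences. If $T=\infty$, then $v$ itself scatters in $H^s$ for $s<1$, however fast its higher norms may grow. If $T<\infty$, then $v$ has a continuation past the time $T$ which scatters. The latter applies in particular to the blowing-up solutions of~\cite{MRRS,BCGS}, which are radial.
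\end{rem}

\begin{rem}\label{Rem2}
The approximation~\eqref{NLSn} enters the proof only through the bound in $H^1\cap L^p$ and the estimates~\eqref{Mor1}--\eqref{Mor2}, the second of which is needed only in the radial case. Hence~\eqref{Main1} holds for any weak solution with these properties (assumed radial if $N=3$ and $\alpha>6$). We do not know whether every weak solution which is bounded in $H^1\cap L^p$ satisfies~\eqref{Mor1}. Likewise, the restriction $\alpha\le6$ serves only to ensure that $H\in L^4(0,\infty)$. Any a priori estimate implying this property would complete the three-dimensional case.
\end{rem}

\section{Dissipation}\label{Dissip}

When $\Im\kappa>0$, the mass identity~\eqref{Mass} gives
\begin{equation}\label{Lp}
\int_0^\infty\|u(t)\|_{L^p}^p\,dt\le\frac{\|u(0)\|_{L^2}^2}{2\Im\kappa}<\infty .
\end{equation}
In~\cite{CCDW}, the flux of mass through a cut-off is estimated by means of $\|\nabla u\|_{L^2}$. No such bound is available here. Instead, we localize by means of symmetries of the equation, so that the flux is controlled by~\eqref{Lp} alone.

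\begin{proof}[Proof of Theorem~$\ref{Diss}$]
Let $w$ be defined by~\eqref{Defw}. We first claim that
\begin{equation}\label{Comp}
\{w(t);\ t\ge0\}\text{ is relatively compact in }L^2(\R^N).
\end{equation}
Given $y,\xi\in\R^N$, set $W_{y,\xi}\varphi(x)=e^{i\xi\cdot x}\varphi(x-y)$ and
\[
v(t,x)=e^{i(\xi\cdot x-|\xi|^2t)}u(t,x-y-2t\xi).
\]
By Galilean invariance, $v$ is a weak solution of~\eqref{NLS}, and $e^{-it\Delta}v(t)=W_{y,\xi}w(t)$. Moreover, $u(t)$ and $v(t)$ have the same Lebesgue norms. In particular,
\[
\|w(t)-W_{y,\xi}w(t)\|_{L^2}^2=2(u(t),u(t))-2\Re(u(t),v(t)).
\]
We apply~\eqref{Polar} and H\"older's inequality to both terms on the right-hand side. For $t\ge s$, this gives
\begin{equation}\label{Flux}
\|w(t)-W_{y,\xi}w(t)\|_{L^2}^2\le\|w(s)-W_{y,\xi}w(s)\|_{L^2}^2+8|\kappa|\int_s^\infty\|u(\tau)\|_{L^p}^p\,d\tau .
\end{equation}
Let $\varepsilon>0$. By~\eqref{Lp}, we may fix $s$ such that the last term in~\eqref{Flux} is at most $\varepsilon$. The set $w([0,s])$ is compact in $L^2$ by Lemma~\ref{Lmass}. Thus there exists $\eta>0$ such that
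\begin{equation}\label{Equi}
\sup_{t\ge0}\|w(t)-W_{y,\xi}w(t)\|_{L^2}^2\le2\varepsilon\quad\text{for }|y|,|\xi|\le\eta .
\end{equation}
For $\xi=0$, this says that the family $(w(t))_{t\ge0}$ is equicontinuous under translations. Next, we take $y=0$ and average~\eqref{Equi} over $|\xi|\le\eta$. The average of $|1-e^{i\xi\cdot x}|^2$ over this ball tends to $2$ as $|x|\to\infty$, so it is at least $1$ outside some ball $\{|x|\le R_0\}$. Therefore
\[
\sup_{t\ge0}\int_{\{|x|>R_0\}}|w(t,x)|^2dx\le2\varepsilon .
\]
The claim~\eqref{Comp} now follows from the Riesz--Kolmogorov theorem.

Suppose $\alpha>\frac2N$. For $\varphi\in\Srn$, estimate~\eqref{Disp} yields $\|e^{it\Delta}\varphi\|_{L^p}^p\le C_\varphi(1+t)^{-\frac{N\alpha}2}$, which is integrable. By~\eqref{Lp} and H\"older's inequality, the integral in~\eqref{Duh} converges as $t\to\infty$. Hence $w(t)$ has a weak limit in $L^2$, and the convergence is strong by~\eqref{Comp}. This proves~(i).

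Suppose now $\alpha\le\frac2N$. By~\eqref{Mass}, $\|u(t)\|_{L^2}^2$ decreases to a limit $M\ge0$, and we assume by contradiction that $M>0$. If $\varphi\in\Srn$, then $\|\,|\cdot|e^{it\Delta}\varphi\|_{L^2}\le C_\varphi t$ for $t\ge1$, so that
\[
\sup_{t\ge1}\|e^{it\Delta}\varphi\|_{L^2(\{|x|>Rt\})}\goto_{R\to\infty}0 .
\]
By~\eqref{Comp}, the set $\{w(t);\ t\ge0\}$ is covered by finitely many balls of $L^2$ with arbitrarily small radius and with centers in $\Srn$. Since $u(t)=e^{it\Delta}w(t)$, it follows that there exists $R$ such that
\[
\int_{\{|x|\le Rt\}}|u(t,x)|^2dx\ge\frac M2
\]
for all $t\ge1$. We conclude as in~\cite{CCDW}. H\"older's inequality on the ball $\{|x|\le Rt\}$ gives
\[
\|u(t)\|_{L^p}^p\ge cM^{\frac p2}(Rt)^{-\frac{N\alpha}2}
\]
with $c>0$. The right-hand side is not integrable at infinity, which contradicts~\eqref{Lp}. This proves~(ii).
\end{proof}

\begin{rem}
Property~(ii) does not extend to $\alpha>\frac2N$. Indeed, let $\varphi\in\Srn$, $\varphi\ne0$, let $u$ be a weak solution with $u(0)=\varepsilon\varphi$, and let $u^+$ be the limit of $e^{-it\Delta}u(t)$. It follows from~\eqref{Duh} and~\eqref{Lp} that
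\[
\bigl|(u^+,\varphi)-\varepsilon\|\varphi\|_{L^2}^2\bigr|\le C\varepsilon^{\frac{2(\alpha+1)}{\alpha+2}} .
\]
The exponent on the right is larger than $1$, so that $u^+\ne0$ if $\varepsilon>0$ is small.
\end{rem}

\end{document}
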